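\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\UU}{\mathcal U}
\newcommand{\h}{\mathfrak h}
\newcommand{\MM}{\mathfrak M}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\HH}{\mathrm H}
\newcommand{\HHH}{\mathrm{HH}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Kn}{\mathrm{K3}^{[n]}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

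\begin{document}

\title[A motivic Torelli theorem in higher dimension]{A motivic Torelli theorem for hyper-K\"ahler varieties of $\Kn$-type and Picard rank at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fu and Vial showed that twisted derived equivalent K3 surfaces have Chow motives which are isomorphic as Frobenius algebra objects. We prove the same statement for all complex projective hyper-K\"ahler varieties of $\Kn$-type whose Picard rank is at least two. Two such varieties are isogenous exactly when their Chow motives are isomorphic as Frobenius algebra objects. This settles the multiplicative Orlov conjecture on the entire Noether--Lefschetz locus of $\Kn$-type, without any finite-dimensionality or Franchetta hypothesis and without an associated K3 surface. The case of Picard rank one is not covered.
\end{abstract}

\maketitle

\section*{Introduction}

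\subsection*{Torelli theorems for motives}
Two complex projective hyper-K\"ahler varieties $X$ and $Y$ are \emph{isogenous} if there is an isomorphism of Hodge structures $\HH^2(X,\Q)\to\HH^2(Y,\Q)$ which respects the Beauville--Bogomolov forms. Huybrechts \cite{Huy} proved that isogenous K3 surfaces are linked by a chain of twisted derived equivalences and have isomorphic Chow motives. Fu and Vial \cite[Theorem~1 and Corollary~2]{FV} showed that the motives are even isomorphic as \emph{Frobenius algebra objects}, and that this characterizes the isogeny class. By \cite[Proposition~2.11]{FV}, such an isomorphism is an isomorphism $\h(X)\to\h(Y)$ which is compatible with the intersection products and sends a point to a zero-cycle of degree one.

Our main result extends their theorem, over $\C$, to every even dimension.

\begin{mainthm}\label{thm:main}
Let $n\geq2$, and let $X$ and $Y$ be complex projective hyper-K\"ahler varieties of $\Kn$-type and of Picard rank at least two. For every Hodge isometry $\varphi\colon\HH^2(X,\Q)\to\HH^2(Y,\Q)$, there is an isomorphism of Frobenius algebra objects $\h(X)\to\h(Y)$ in the category of rational Chow motives which acts as $\varphi$ on the transcendental part of $\HH^2$.
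\end{mainthm}

In particular, the Chow rings of $X^k$ and $Y^k$ are isomorphic for all $k$. Call $X$ and $Y$ \emph{twisted derived equivalent} if they are joined by a chain of varieties of $\Kn$-type in which consecutive members have equivalent derived categories of twisted sheaves, for some Brauer classes.

\begin{maincor}[Motivic Torelli theorem]\label{cor:torelli}
For $X$ and $Y$ as in Theorem~\ref{thm:main}, the following conditions are equivalent:
\begin{enumerate}[(i)]
\item $X$ and $Y$ are isogenous;
\item $X$ and $Y$ are twisted derived equivalent;
\item $\h(X)\simeq\h(Y)$ as Frobenius algebra objects;
\item $\h(X)\simeq\h(Y)$ as algebra objects;
\item $\HH^*(X,\Q)\simeq\HH^*(Y,\Q)$ as graded algebras with Hodge structure.
\end{enumerate}
\end{maincor}

The hypothesis on the Picard rank holds, for instance, for the variety of lines on any special cubic fourfold, whether or not the cubic has an associated twisted K3 surface. It is automatic for moduli spaces of sheaves on K3 surfaces. Hence the statement on Hilbert schemes in \cite[Corollary~1]{FV} extends as follows.

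\begin{maincor}[Moduli spaces of sheaves]\label{cor:moduli}
Let $X$ and $Y$ be moduli spaces of stable sheaves, for primitive Mukai vectors and generic polarizations, on two isogenous complex projective K3 surfaces. If $\dim X=\dim Y\geq4$, then $\h(X)\simeq\h(Y)$ as Frobenius algebra objects.
\end{maincor}

\subsection*{The multiplicative Orlov conjecture}
Fu and Vial conjectured that derived equivalent hyper-K\"ahler varieties have isomorphic motives as Frobenius algebra objects \cite[Conjecture~4.7]{FV}, and asked the same for twisted equivalences \cite[Question~1]{FV}. Corollary~\ref{cor:torelli} answers both for $\Kn$-type in Picard rank at least two.

For Chow motives, the conjecture was known for birational varieties \cite{Rie} and for Hilbert schemes of isogenous K3 surfaces \cite{FV}. The closest later work is that of Maulik, Shen and Yin \cite{MSY}. Using Markman's hyperholomorphic bundles \cite{M4}, they constructed multiplicative isomorphisms between the \emph{homological} motives of isogenous varieties of $\Kn$-type, in any Picard rank. They lifted these to Chow motives for moduli spaces on a K3 surface of Picard rank one, assuming a Franchetta conjecture for its powers. Corollary~\ref{cor:moduli} removes that assumption. Abuaf \cite{Abu} has since treated homological motives for arbitrary hyper-K\"ahler varieties.

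\subsection*{Lagrangian correspondences and the intersection product}
Fourier--Mukai transforms do not preserve the small diagonal, but they behave well on rigid Lagrangian subvarieties. We therefore encode the intersection product of $X$ in a Lagrangian correspondence: a projective bundle $Z$ over a product $X\times M_2$, embedded in a third hyper-K\"ahler variety $M_3$. Multiplication by a set of generators of $\h(X)$ is obtained from $Z$ and from a \emph{divisor} on $M_3$ (\S\ref{sec:Z}). We show that Markman's equivalences preserve $Z$ modulo rational equivalence, and that the Lie algebra generated by divisors and their Fourier conjugates acts on the Chow motive of $M_3$. A Weyl group element then converts an equivalence into an algebra isomorphism (\S\ref{sec:lift}).

Both statements rest on a support theorem (\S\ref{sec:support}), proved by deforming a complex in a very general non-commutative direction. Studying a kernel on the generic fibre of a formal deformation is an idea of Huybrechts, Macr\`i and Stellari \cite{HMS}. For quantized kernels and holonomic modules, see \cite{ABP,KS}, and for the first-order theory of Lagrangians, see \cite{Bec2}. Our use of units is modelled on the theory of $\mathrm{SL}_2$ over number rings \cite{Ser}. For Hilbert schemes, the Lie algebra action and the multiplicativity of its grading are due to Oberdieck \cite{Ob1} and to Negu\c{t}, Oberdieck and Yin \cite{NOY}.

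\subsection*{Notation and conventions}
We work over $\C$, with rational coefficients. An \emph{operator} from $X$ to $Y$ is any element of $\CH^*(X\times Y)$. Its component in $\CH^{\dim X+j}$ has \emph{degree} $j$, so morphisms of motives are the operators of degree zero. An operator is \emph{filtered} if it has no component of negative degree. Multiplication by $a\in\CH^*(X)$ is denoted by $e_a$.

A \emph{twisted} sheaf on $P$ is a sheaf of weight one on a gerbe banded by roots of unity. The gerbe has a class in $\HH^2(P,\Q/\Z)$ and the same rational Chow ring as $P$. Thus a twisted complex $K$ has Chern classes and a Mukai vector $v(K)=\ch(K)\sqrt{\mathrm{td}_P}$ in $\CH^*(P)$.

For $M$ hyper-K\"ahler, the Looijenga--Lunts--Verbitsky (LLV) algebra acting on $\HH^*(M)$ is $\mathfrak{so}(\HH^2(M)\oplus U_0)$, where $U_0$ is a rational hyperbolic plane. An automorphism of a variety of $\Kn$-type acting trivially on $\HH^2$ is the identity \cite{Bea,HT}.

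\section{Kernels with a Lagrangian Mukai vector}\label{sec:support}

This section shows that the cohomology class of a sufficiently rigid complex controls the support of its class in $K$-theory. We then apply this to autoequivalences.

\subsection{A support theorem}
\begin{prop}\label{prop:support}
Let $P$ be a product of projective varieties of $\Kn$-type (for various $n$), of dimension $2d$, with symplectic form $\sigma$. Let $Z\subset P$ be a smooth connected Lagrangian such that $\HH^2(P)\to\HH^2(Z)$ is onto, with kernel $\Xi$. Let $K$ be a twisted perfect complex such that $v(K)$ is homologous to $\pm[Z]$ and $\dim\Ext^2(K,K)\leq b_2(Z)$. Then
\[
[K]=\sum_j(-1)^j[F_j]
\]
in $K$-theory, where each $F_j$ is a twisted sheaf with the following properties: every component of its support is Lagrangian, and the cohomology class of its $d$-cycle is annihilated by $\Xi$. If $K$ has Tor-amplitude in $[0,d]$, then $F_j=0$ for $j\neq d$.
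\end{prop}

\begin{proof}
\emph{Step 1: first order.} Let $\chi_F\colon\HHH^2(P)\to\Ext^2(F,F)$ be the characteristic map of a complex $F$. The modified Hochschild--Kostant--Rosenberg isomorphisms identify $\HHH^2(P)$ with $\HH^2(\OO_P)\oplus\HH^1(T_P)\oplus\HH^0(\bigwedge^2T_P)$, and its action on Hochschild homology with contraction on $\HH^*(P,\C)$ \cite{CRV}. The trace map is linear over Hochschild cohomology, so
\begin{equation}\label{eq:char}
\chi_F(\xi)=0\quad\Longrightarrow\quad\xi\cdot v(F)=0\ \text{ in }\HH^*(P,\C);
\end{equation}
compare \cite{Bec2}. All of this applies to twisted complexes, because the two pull-backs of the gerbe to $P\times P$ agree canonically on the formal neighbourhood of the diagonal.

Wedging with $\sigma$ and contracting with $\sigma^{-1}$ generate a copy of $\sll_2$. Its Weyl element conjugates the action of $\HHH^2(P)$ to cup product with $\HH^2(P,\C)$. It fixes $[Z]$, which has weight zero and is killed by $\sigma$. So the annihilator $\mathfrak a\subset\HHH^2(P)$ of $[Z]$ corresponds to $\{a: a\cup[Z]=0\}$. The latter is $\Xi_\C$, by hard Lefschetz on $Z$. Thus $\mathfrak a$ has codimension $b_2(Z)$. By \eqref{eq:char} and the hypothesis, $\chi_K$ is surjective with kernel $\mathfrak a$.

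Choose $\xi\in\mathfrak a$ very general. Its bivector part is non-degenerate, since $\sigma^{-1}\in\mathfrak a$. Moreover, a rational class killed by $\xi$ is killed by all of $\mathfrak a$. Suppose $F$ is a sheaf with $\chi_F(\xi)=0$. Then $v(F)$ is killed by $\sigma^{-1}$ and $\bar\sigma$, and, being real, by $\sigma$. It is therefore $\sll_2$-invariant, hence of pure type $(d,d)$ and killed by $\Xi$. So $F$ has dimension at most $d$, and $v(F)$ is homologous to its $d$-cycle. This effective cycle is killed by $\sigma\bar\sigma$, so its components are Lagrangian.

\emph{Step 2: all orders.} Represent the twist by an Azumaya algebra $\mathcal B$, and take a finite affine cover of $P$ closed under intersections. The presheaves of $\mathcal B$-modules on this cover are the modules over the left Noetherian algebra $R=\bigoplus_{V'\subseteq V}\mathcal B(V')$. Coherent twisted sheaves form a full subcategory of finitely generated $R$-modules, closed under kernels and cokernels, with the same Ext groups. Furthermore $\HHH^*(R)=\HHH^*(P)$, compatibly with characteristic maps. See \cite[\S7]{LV} and \cite{Low}; the comparison is local on $P$ and is the same for $\mathcal B$ as for $\OO_P$. Note that $\HHH^3(R)\simeq\HH^3(P,\C)=0$.

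Resolve $K$ by a bounded above complex $Q$ of finite free $R$-modules. The pair $(R,Q)$ deforms to first order in the direction $\xi$. Given a deformation to some order, the algebra extends to the next order, because $\HHH^3(R)=0$. The obstruction to extending the differential lies in $\Ext^2(K,K)$. Changing the new term of the product by a cocycle $\xi'$ changes this obstruction by $\chi_K(\xi')$, so it can be made zero. We obtain a flat deformation $(\tilde R,\tilde Q)$ over $\C[[\hbar]]$.

Let $\tilde F_j$ be $H^j(\tilde Q)$ modulo $\hbar$-torsion, and put $F_j=\tilde F_j/\hbar\tilde F_j$. These are the limit terms of the Bockstein spectral sequence. It starts from the cohomology sheaves of $K$, and it degenerates at a finite page because $\tilde R$ is Noetherian. Hence the $F_j$ are coherent twisted sheaves, and $[K]=\sum(-1)^j[F_j]$. Each $F_j$ deforms in the direction $\xi$, so Step~1 applies to it.

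For $V$ in the cover, a lifted idempotent cuts out of $\tilde R$ a deformation $A$ of $\mathcal B(V)$, along which $F_j(V)$ deforms flatly. \'Etale locally, $A/\hbar^2$ is a matrix algebra over a deformation of $\OO_P$ with non-degenerate bracket. By Gabber's theorem \cite{Gab}, the support of $F_j$ is coisotropic. It therefore has no component of dimension less than $d$.

\emph{Step 3: the last assertion.} Call a finite $A[\hbar^{-1}]$-module $E$ \emph{small} if it has a lattice $E_0$ whose reduction is supported in codimension at least $d$. There are injections
\[
\Ext^i_A(E_0,A)/\hbar\hookrightarrow\Ext^i_{A/\hbar}(E_0/\hbar,A/\hbar).
\]
So $\Ext^i(E,A[\hbar^{-1}])$ is small for all $i$, and zero for $i<d$. The component $Q_V$ of $\tilde Q[\hbar^{-1}]$ is perfect of amplitude $[0,d]$, with small cohomology. Its dual lives in degrees $\leq0$ by the amplitude, and in degrees $\geq0$ by the vanishing just proved. The dual is thus a single small module. Dualizing again shows that $Q_V$ has cohomology only in degree $d$.
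\end{proof}

\begin{cor}\label{cor:trivial}
Let $M$ be projective of $\Kn$-type. If the Mukai vector of an autoequivalence of a twisted derived category of $M$ is homologous to the diagonal, then it is a multiplication operator.
\end{cor}

\begin{proof}
The kernel $K$ has $\Ext^2(K,K)\simeq\HHH^2(M)$, so Proposition~\ref{prop:support} applies with $Z=\Delta_M$. It suffices to show that the cycle $C$ of each $F_j$ is supported on $\Delta_M$.

Let $\omega$ be a Ricci-flat K\"ahler form, and use subscripts for pull-backs to $M\times M$. On $C$ we have $\sigma_1=\sigma_2$, hence $\omega_1^{2n}=\omega_2^{2n}$. By the arithmetic-geometric mean inequality, $(\omega_1+\omega_2)^{2n}\geq(2\omega_1)^{2n}$ pointwise, with equality only where $\omega_1=\omega_2$. The integrals over $C$ agree, since $\omega_1-\omega_2$ kills $[C]$. So each component of $C$ is locally the graph of a holomorphic isometry. As $M$ is complete, real analytic and simply connected, this isometry extends to an automorphism. It fixes $\sigma$ and every K\"ahler class, so it is the identity.
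\end{proof}

\subsection{The N\'eron--Severi Lie algebra}
\begin{thm}\label{thm:lie}
Let $\Phi$ be the Mukai vector of an equivalence between twisted derived categories of projective varieties $M$ and $M'$ of $\Kn$-type. Assume that $\NS(M)_\Q$ is an anisotropic plane. Assume also that, in cohomology, the operators $\Phi^{-1}e_{a'}\Phi$ with $a'\in\NS(M')_\Q$ form the degree $-2$ part of $\mathfrak{so}(\NS(M)_\Q\oplus U_0)$. Then the Lie algebra generated by these operators and by the $e_a$ with $a\in\NS(M)_\Q$ acts faithfully on $\HH^*(M)$.
\end{thm}

\begin{proof}
We have $\mathfrak{so}(\NS(M)_\Q\oplus U_0)\simeq\sll_2(\mathbb K)$ for a real quadratic field $\mathbb K$. Write the two families of operators as $E(x)$ and $F(y)$, with $x,y\in\mathbb K$, so that they lift the upper and lower nilpotent matrices. For $x,y$ in a suitable non-zero ideal $I\subset\OO_{\mathbb K}$, the operators $\exp E(x)$ and $\exp F(y)$ come from autoequivalences. Let $G$ be the group they generate.

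Let $\mathfrak z$ be the space of homologically trivial multiplication operators that commute with all $F(y)$. They also commute with all $E(x)$. By Corollary~\ref{cor:trivial} for $M$ and for $M'$, an element of $G$ acting trivially on cohomology lies in $\exp\mathfrak z$.

Take $0\neq x\in I$ and a unit $\varepsilon\equiv1\bmod xI$ of norm one, and put $y=(\varepsilon-1)/x$. Then
\[
T=\exp F(-y/\varepsilon)\,\exp E(x)\,\exp F(y)\,\exp E(-x/\varepsilon)\in G
\]
lifts $\mathrm{diag}(\varepsilon,\varepsilon^{-1})$. Hence, for all $x'$,
\begin{equation}\label{eq:unit}
TE(x')T^{-1}\equiv E(\varepsilon^2x'),\qquad TF(x')T^{-1}\equiv F(\varepsilon^{-2}x')\pmod{\mathfrak z}.
\end{equation}
Extend scalars to $\R$. Write $x=(x_+,x_-)$, $\varepsilon=(s,s^{-1})$ and $E(x)=x_+E_++x_-E_-$, and likewise for $F$. For fixed $x$, the congruences \eqref{eq:unit} are Laurent polynomial in $s$. They hold for infinitely many $s$, hence identically. Their derivatives at $s=1$ are Laurent polynomial in $x_\pm$. These hold on a Zariski dense set, hence identically as well.

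Put $H_\pm=[E_\pm,F_\pm]$. The part of total degree zero in $x_\pm$ of $dT/ds$ at $s=1$ is
\[
H_+-H_-+\frac{x_-}{x_+}[E_-,F_+]-\frac{x_+}{x_-}[E_+,F_-].
\]
Comparing coefficients gives two facts modulo $\mathfrak z$. First, $H=H_+-H_-$ satisfies $[H,E_\pm]\equiv\pm2E_\pm$ and $[H,F_\pm]\equiv\mp2F_\pm$. Second, $C=[E_\pm,F_\mp]$ commutes with the four generators. The first fact gives $[H,C]=\pm4C$. The second gives $[H,C]=0$, since $H$ is a combination of commutators of generators. So $C=0$. It follows that, after adding elements of $\mathfrak z$ to $E_\pm$ and $F_\pm$, we have two commuting $\sll_2$-triples.

It remains to prove $\mathfrak z=0$. Let the diagonal $\sll_2$ act on $\CH^*(M)_\R$, with raising operator $E$, and let $1^\circ$ be the component of $1$ of weight $-2n$. It is homologous to $1$, so it is a unit. For $z\in\mathfrak z$, the class $z(1^\circ)$ has weight $-2n$ and positive codimension. Now $E^{2n}$ is injective in weight $-2n$, and it kills $\CH^{>0}(M)$. Thus $z(1^\circ)=0$, and $z=0$.
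\end{proof}

\section{Markings and hyperholomorphic bundles}\label{sec:markman}

Here we put Markman's results in a form that is uniform in the dimension.

\subsection{Markings}\label{ss:mark}
Let $\Lambda$ be the Mukai lattice, with an orientation of its positive four-spaces. The group of isometries preserving it is $\mathrm O^+$. Let $w\in\Lambda$ be primitive, with $w^2=2m-2>0$. Consider a K3 surface $S$, an oriented isometry $\tilde\HH(S,\Z)\simeq\Lambda$, and a smooth projective moduli space $M$ of stable sheaves of class $w$, with universal sheaf $\UU$. Then $\HH^2(M,\Z)=w^\perp$. Let $u_w\in\Lambda\otimes\HH^*(M)$ be the product of $v(\UU)$ with the exponential of the class in $\HH^2(M)$ that makes its degree two part orthogonal to $w$. We use the following facts.

\begin{itemize}
\item The components of $u_w$ generate $\HH^*(M)$. The diagonal is homologous to $c_{2m}$ of the relative Ext complex $R\mathcal Hom(\UU,\UU)[1]$ on $M\times M$ \cite{M1}.
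\item All these marked manifolds lie in one component $\MM_w$ of the marked moduli space. Parallel transport identifies the cohomology rings of its members canonically, and matches the classes $u_w$. Each $g\in\mathrm O^+(\Lambda)$ fixing $w$ preserves $\MM_w$, and acts on cohomology by the ring automorphism $\gamma(g)$ such that $g\otimes\gamma(g)$ fixes $u_w$ \cite{M2}; see also \cite[\S2]{Ob2}.
\item Two projective members of $\MM_w$ with the same period are birational, compatibly with the markings of their transcendental lattices \cite{M3}. Their motives are then isomorphic as Frobenius algebra objects, by \cite{Rie} and \cite[\S4.3]{FV}.
\end{itemize}

We let $\delta\in w^\perp$ be any class congruent to $w$ modulo $2\Lambda$.

\subsection{Elementary isogenies}
Let $U\subset\Lambda$ be a hyperbolic plane with isotropic basis $x,y$, and let $k\geq2$. Define $t_k$ by $x\mapsto kx$ and $y\mapsto y/k$, and define $g_U$ by $x\leftrightarrow y$. Both are the identity on $U^\perp$.

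\begin{prop}\label{prop:bundle}
There are $\lambda,\lambda'\in U_\Q$ and $\tau\in\mathrm{SO}(U_\Q\oplus U_0)$, equal to $t_kg_U$ on $U_\Q$ and exchanging the isotropic lines of $U_0$, with the following property. Let $w\perp U$. Let $M,M'\in\MM_w$ be projective, and suppose that $t_k\colon\HH^2(M)\to\HH^2(M')$ is a Hodge isometry taking some K\"ahler class to a K\"ahler class. Then $M\times M'$ carries a vector bundle, twisted by the class $(\lambda+\delta/2,\lambda'+\delta/2)$, which is the kernel of an equivalence. Its Mukai vector acts on cohomology as $\pm\tau\circ\gamma(g_U)$, where $\tau$ acts through the LLV representation.
\end{prop}

\begin{proof}
The bundle is Markman's \cite{M4}, and it gives an equivalence by \cite{KK}; see the summary in \cite[\S1]{MSYZ}. We recall the construction to check that $\lambda,\lambda',\tau$ do not depend on $w$.

One starts with a universal bundle of rank $k$ on a product of two K3 surfaces. It acts on Mukai lattices by $\phi=e^{-\lambda'}\phi_0e^{-\lambda}$, where $\phi_0$ reverses degrees and $k\lambda$ is primitive. Up to markings, $\phi_0$ acts on $\HH^2$ as the reflection in a primitive class of square $2k$. Since $t_k$ is the product of the reflections in $x+y$ and $x+ky$, we can arrange that $\phi_0=-t_k$ on $\HH^2$. Integrality of $\phi$ gives $t_ka\equiv(a,k\lambda)\lambda'$ modulo integral classes, for all integral $a$. So $\lambda$ and $\lambda'$ lie in $U_\Q$ modulo integral classes.

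Conjugation by the Bridgeland--King--Reid equivalence gives a bundle on the product of the Hilbert schemes of $m$ points. Its slope is $-(\lambda+\delta/2,\lambda'+\delta/2)$ modulo integral classes, and it induces $t_k\oplus\id_\delta$ \cite[(7.11) and Corollary~7.3]{M4}. Choose an oriented isometry with $\Lambda$ that is the identity on $U$ and sends $(1,0,1-m)$ to $w$. The bundle, normalized to have $c_1=0$, then deforms along twistor paths to $M\times M'$ \cite[\S1]{MSYZ}.

The same conjugation, combined with parallel transport, defines an action $\Theta$ of $\mathrm O^+(\tilde\HH(S,\Z))$ on $\HH^*(S^{[m]})$ which normalizes the LLV algebra. After conjugating by $\exp(\pm\delta/2)$, the induced action on the LLV algebra is the obvious one \cite[\S7]{M4}, \cite[Theorem~7.4]{Bec1}. Now $\Theta(g_U)=\gamma(g_U)$, and $\Theta(e^a)=\exp(e_a)$. The conjugates of the $e^a$ generate $\mathrm{SO}^+$ \cite{GHS}, so $\Theta$ is the LLV action on that subgroup. Our bundle acts by $\pm\Theta(\pm\phi)$ before normalization. The inner sign is $-$, because the induced isometry is $t_k\oplus\id_\delta$. Hence $\tau=-\phi_0g_U$ works.
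\end{proof}

\section{A Lagrangian correspondence}\label{sec:Z}

Fix a subspace $N\subset\Lambda_\Q$ of signature $(2,1)$, and let $\Omega_N$ be the domain of periods orthogonal to $N$. Call a pair $w_1,w_2\in N\cap\Lambda$, with sum $w_3$, \emph{admissible for $N$} if it is a basis of a primitive sublattice $H$, and
\[
w_1^2>0,\qquad w_2^2>0,\qquad(w_1-w_2)^2\leq-4,\qquad N\cap w_3^\perp\text{ is anisotropic}.
\]
Fix such a pair. Put $w_j^2=2n_j-2$ and $r=(w_1,w_2)\geq4$. Let $b$ span $N\cap H^\perp$, so that $b^2>0$, and let $D$ span $H_\Q\cap w_3^\perp$.

We say that some classes in rings $\CH^*(T\times M)$ \emph{generate} $\h(M)$ if $\Delta_M$ is obtained from them and from $1$ by sums, products, and operators acting on the auxiliary factors $T$.

\subsection{Construction}
\begin{prop}\label{prop:Z}
For $p$ in a comeagre subset of $\Omega_N$, there exist the following: projective $M_j\in\MM_{w_j}$ of period $p$ and Picard rank two, for $j=1,2,3$; a twisted bundle $W$ of rank $r$ on $B=M_1\times M_2$; and an embedding $i\colon Z\to M_3$ of the bundle of lines $\pi\colon Z=\PP(W)\to B$. After rescaling $b$ and $D$, they have these properties.
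\begin{enumerate}[(a)]
\item $i^*a=\pi^*(a_1+a_2)$ for $a\in H^\perp$, and $i^*D=\zeta:=c_1(\OO(1))$. Also $K_Z\equiv\delta_1+\delta_2+\delta_3\bmod 2$.
\item The class of $Z$ in $\HH^*(B\times M_3)$, and the scaling of $D$, depend only on $(w_1,w_2)$. The cohomology classes $[Z]$ and $\ch(W)$ are fixed by $\gamma(g)$ whenever $g$ is the identity on $H$. The component of $\ch_2(W)$ in $H^\perp\otimes H^\perp$ is, up to sign, the dual of the quadratic form.
\item The class $b$ is ample on $M_1$ and $M_2$ and nef on $M_3$. The class $b+\epsilon D$ is ample on $M_3$ for small $\epsilon>0$.
\item The classes $\ch_l(W)$ generate $\h(M_1)$ and $\h(M_2)$.
\item Let $\{j,k\}=\{1,2\}$. In $\CH^*(M_j\times Z)$, the graph of $Z\to M_j$ is a polynomial in divisors, classes pulled back from $M_j\times M_k$, and classes pulled back from $M_j\times M_3$.
\end{enumerate}
\end{prop}

By (a), $Z$ is Lagrangian in $P=B\times M_3$ for the form $\sigma_1+\sigma_2-\sigma_3$, and $\HH^2(P)\to\HH^2(Z)$ is onto. The normal bundle of $i$ is $\Omega_\pi$. Let $\alpha=\pi_*i^*$, an operator from $M_3$ to $B$. The self-intersection formula gives
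\begin{equation}\label{eq:key}
\alpha\circ e_D^l\circ{}^t\alpha=(-1)^{r-1}\,l!\,e_{\ch_l(W^\vee)}\qquad(l\geq0).
\end{equation}
Indeed, if $Q(\zeta)=c_r(W(1))$, then $c_{r-1}(T_\pi)=Q'(\zeta)$. So $\pi_*(\zeta^lc_{r-1}(T_\pi))$ is the $l$-th power sum of the roots of $Q$. In particular, $\alpha\circ{}^t\alpha=\pm r$.

\begin{proof}[Proof of Proposition~\ref{prop:Z}]
We build everything at a dense set of special periods, where $Z$ is a flipping locus for rank two sheaves as in \cite{EG}. We then deform to the very general nearby periods.

\emph{Step 1: special periods.} The primitive embedding of $H$ in $\Lambda$ is unique up to isometry. So there is an isotropic $\beta\in\Lambda$ such that, in suitable coordinates, $\beta=(0,0,1)$, $w_2=(1,0,*)$ and $w_1=(1,L,*)$ with $L$ primitive. Here $L^2=(w_1-w_2)^2\leq-4$.

Apply to $\beta$ high powers of Eichler transvections of $H^\perp$. The resulting lines accumulate at a dense set of rational isotropic lines of $H^\perp$, hence at all real ones. Every $p\in\Omega_N$ is orthogonal to such a real line, and that line is not contained in $N_\R$. Thus the periods orthogonal to some such $\beta$ are dense in $\Omega_N$. Likewise, the directions of the classes $A$ in the K3 lattice with $(A,L)$ prescribed accumulate at every direction in $L^\perp$. So we may also assume that such an $A$, independent of $N$ and $\beta$, is algebraic.

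These periods are those of projective K3 surfaces $S$. After twisting by $A$, we have $\chi(w_1)=\chi(w_2)+1$. A general positive algebraic class $\omega\perp L$ is orthogonal to no $(-2)$-class. Using the Weyl group and the sign of $\HH^2(S)$, we may assume that $\omega$ is ample and that $\tilde\HH(S,\Z)\simeq\Lambda$ is oriented.

\emph{Step 2: the special fibre.} Let $M_j$ be the moduli space of $\omega$-Gieseker stable sheaves of class $w_j$, with universal sheaf $\UU_j$. Then $M_1$ and $M_2$ are Hilbert schemes. The space $M_3$ is fine and projective, because $w_3$ has rank two and odd Euler characteristic. (The wall $L^\perp$ disappears under a small deformation of $(S,\omega,w_3)$, so \S\ref{ss:mark} applies to $M_3$.) Put $W_{jk}=R\mathcal Hom(\UU_j,\UU_k)[1]$ on $M_j\times M_k$.

Neither $L$ nor $-L$ is effective, so there are no non-zero maps between $F_1\in M_1$ and $F_2\in M_2$ in either direction. Hence $W_{12}$ is a bundle of rank $r$, with dual $W_{21}$. Every non-split extension $0\to F_2\to G\to F_1\to0$ is stable, since a destabilizing subsheaf would map isomorphically onto $F_1$. As $\Hom(F_2,F_1)=0$ for all $F_1,F_2$, the resulting map $i\colon Z=\PP(W_{12})\to M_3$ is injective on points and on tangent vectors.

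By stability, any non-zero map $G\to F_1$ or $F_2\to G$, with $G\in M_3$, comes from such an extension. There are no non-zero maps in the opposite directions. So $W_{31}$ and $W_{23}$ are sheaves of homological dimension one, whose fibre dimension jumps by one along a copy of $Z$. The universal extension $0\to\UU_2(1)\to\UU_3\to\UU_1\to0$ (up to a line bundle on $Z$) gives triangles
\begin{equation}\label{eq:tri}
W_{11}\to W_{31}\to W_{21}(-1),\qquad W_{22}(1)\to W_{23}\to W_{21}
\end{equation}
on $M_1\times Z$ and $M_2\times Z$ respectively.

It also gives $i^*u_{w_3}=u_{w_1}e^{y_1}+u_{w_2}e^{y_2}$ with $y_1,y_2\in\HH^2(Z)$. The difference $y_2-y_1$ is the hyperplane class for the twist of $W_{12}$ whose Chern character is the Mukai pairing of $u_{w_1}$ and $u_{w_2}$. The normalization of $u_{w_3}$ then determines both $y_j$. Thus $\HH^*(Z)$, $\pi_*$ and $i^*$ are expressed in terms of the $u_{w_j}$ alone. Let $W$ be the twist of $W_{12}$ for which $\zeta=i^*D$. This proves (b) and the first two claims of (a).

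For the parity claim, put $\theta_j(x)=c_1(\mathrm{pr}_!(\UU_j\otimes x^\vee))$ for $x\in\Lambda$. Modulo two, $\delta_j\equiv\theta_j(w_j)$, and
\[
i^*\theta_3(w_3)\equiv\theta_1(w_1)+\theta_2(w_2)+\big(\theta_1(w_2)+\theta_2(w_1)+r\,c_1(\OO(1))\big).
\]
The bracket is congruent to $c_1(W_{12}(1))=-K_Z$.

\emph{Step 3: deformation.} We deform over the $20$-dimensional germ $\Omega$ of common periods orthogonal to $H$. We have $\dim\mathrm{Def}(P)=63$, $h^0(N_{Z/P})=0$ and $h^1(N_{Z/P})=h^{1,1}(Z)=43$. So $Z$ deforms over a locus of dimension at least $20$. On that locus, the kernel $\{(a,a,-a):a\in H^\perp\}$ of restriction to $Z$ is a sub-Hodge structure. The locus is therefore $\Omega$.

For $j=1,2$, Addington \cite{Add} shows that the functor with kernel $\UU_j$, followed by its right adjoint, is $\id\otimes\HH^*(\PP^{n_j-1})$. Hence the self-Ext groups of $W_{jl}$ and of $W_{lj}$ are $\Ext^*(\UU_l,\UU_l)\otimes\HH^*(\PP^{n_j-1})$. The relative Ext sheaves of $\UU_l$ over $M_l$ are $\OO$, $T_{M_l}$ and $\OO$. So these groups vanish in odd degrees, and have dimension at most $24$ in degree two.

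Let $W_{jk}$ be one of $W_{21},W_{31},W_{23}$, normalized as a twisted sheaf with trivial determinant. Its obstructions lie in the traceless part of $\Ext^2$, of dimension at most $22$. So it deforms formally over a locus of dimension at least $42-22=20$ in $\mathrm{Def}(M_j\times M_k)$. The mixed component of its $\ch_2$ is, up to sign, the projection $w_j^\perp\to w_k^\perp$ along $w_j$. This map is the identity on $H^\perp$ and is not an isometry, so it remains a morphism of Hodge structures only along $\Omega$. Thus $W_{jk}$ deforms formally over $\Omega$. The scheme $\operatorname{Proj}\operatorname{Sym}W_{jk}$ is a local complete intersection of the expected dimension, and $W_{jk}$ is the direct image of a root of its relative canonical bundle. Artin approximation for the Kuranishi space of this scheme over $M_j\times M_k$ makes the deformation analytic. By rigidity, $Z$ remains $\PP(W)$. Properties (a) and (b) are topological, so they persist.

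\emph{Step 4: generation.} We treat $M_1$; the case of $M_2$ is the same. On the special fibre, Addington's theorem says that the convolution of $W_{12}$ and $W_{21}$ over $M_2$ is $\bigoplus_{l=0}^{n_2-1}W_{11}[-1-2l]$. The odd self-Ext groups vanish, so this decomposition extends to nearby fibres. It defines a twisted deformation of $W_{11}$.

The trace map $W_{11}\to\OO_\Delta[-1]$ extends, as its obstruction group is $\Ext^1(\UU_1,\UU_1)=0$. The Serre duality between $W_{11}$ and its transpose extends by rigidity. Therefore $W_{11}$ remains a vector bundle of rank $2n_1-2$ off the diagonal. So $c_{2n_1-1}(W_{11})=0$, and $c_{2n_1}(W_{11})$ is a multiple of the diagonal. By \S\ref{ss:mark},
\[
c_{2n_1}(W_{11})=\Delta_{M_1}\quad\text{in }\CH^{2n_1}(M_1\times M_1);
\]
for moduli spaces of sheaves, this identity appears in \cite{MZ,Bul}. It is unaffected by twisting $W_{11}$ by a rational divisor. Grothendieck--Riemann--Roch for the convolution now proves (d).

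In the first triangle of \eqref{eq:tri}, the slopes of $W_{31}$ and $W_{21}(-1)$ differ by a class fixed by all the $\gamma(g)$ in (b). This class stays of type $(1,1)$ over $\Omega$, so the two twists match in the family. Moreover $\Ext^1(W_{31},W_{21}(-1))=0$ on $M_1\times Z$, because $W_{21}$ is rigid and $R\pi_*\OO(-1)=0$. So the second arrow of the triangle deforms. By rigidity, its fibre is a twist of the pull-back of $W_{11}$. Taking $c_{2n_1}$ proves (e).

\emph{Step 5: positivity.} For very general nearby $p\in\Omega_N$, we have $\NS(M_j)_\Q=N\cap w_j^\perp$, so $M_j$ is projective. Every curve on it specializes to an effective curve on the special fibre. So the orthogonal projection to $N_\R$ takes nef classes on the special fibre to nef classes, and K\"ahler classes to ample classes.

The Donaldson class of $\omega$ lies in $H^\perp$, has positive square, and is nef on all three special fibres \cite[\S8.2]{HL}. It projects to a non-zero multiple of $b$, which we take to be positive. On each Hilbert scheme, a small multiple of $L$ and a small negative multiple of the exceptional divisor can be added to it so as to give a K\"ahler class in $H^\perp$. Hence $b$ is ample on $M_1$ and $M_2$. On $M_3$, it is nef and trivial on the fibres of $\pi$, on which $D$ is positive. As the Picard rank is two, (c) follows.
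\end{proof}

\subsection{Rigidity of the cycle}
\begin{lem}\label{lem:unique}
The only effective cycle on $B\times M_3$ homologous to $Z$ is $Z$ itself.
\end{lem}

\begin{proof}
Let $C$ be such a cycle. Its components are Lagrangian. Put $d=\dim B$, so that $\dim Z=d+r-1$ and $\dim M_3=d+2r-2$. A multiple of $b$ defines a birational contraction of $M_3$, which is semismall \cite{Kal}.

Let $C_3$ be the push-forward of $C$ to $M_3$. Since $b^{d+1}\cdot C_3=0$ in cohomology, each component of $C_3$ is contracted to dimension at most $d$. By semismallness, the dimension is exactly $d$. Cut with $d$ general members of a multiple of $|b|$. Then $C_3-Z$ becomes a homologically trivial combination of middle-dimensional fibre components of a semismall map, with self-intersection $(C_3-Z)^2b^d=0$. The intersection form on such components is definite \cite[Theorem~2.4.1]{dCM}. Therefore $C_3=Z$.

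So some component $C_0$ of $C$ is the graph of a rational map $\psi\colon Z\dashrightarrow B$, and $\psi^*\sigma_B=\pi^*\sigma_B$. Comparing the kernels and the volumes of these forms gives $\psi=\phi\circ\pi$, with $\phi$ a birational self-map of $B$.

Write $b_B=b_1+b_2$, and let $A$ be ample on $M_3$. Intersecting $C$ and $Z$ with the nef classes $b_B\,b_3^{d-1}A^{r-1}$ gives $\phi^*b_B\cdot b_B^{d-1}\leq b_B^d$ on the graph of $\phi$. This forces equality in the Khovanskii--Teissier inequality. So $\phi^*b_B$ and $b_B$ are numerically equivalent on the graph \cite[Theorem~D]{BFJ}. As $b_B$ is ample, $\phi$ is an automorphism preserving $b_B$. Then $C_0$ has the same degree as $Z$ with respect to $b_B+A$, whence $C=C_0$. Finally, $\alpha$ is surjective on cohomology by \eqref{eq:key}. So $\phi$ acts trivially on $\HH^*(B)$, and it is the identity.
\end{proof}

\section{Lifting an elementary isogeny}\label{sec:lift}

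Let $(w_1,w_2)$ be admissible for $N$, let $U\subset H^\perp$ be a hyperbolic plane, and put $t=t_k$. The pair is also admissible for $tN$. Suppose that Proposition~\ref{prop:Z} applies to $(N,p)$ and to $(tN,tp)$. We mark the objects attached to the latter with a prime; thus $b'=tb$.

\begin{thm}\label{thm:step}
For either sign, there is an isomorphism of Frobenius algebra objects $\h(M_1)\to\h(M_1')$ acting as $\pm t$ on $N^\perp$.
\end{thm}

The proof fills this section. By Proposition~\ref{prop:Z}(c), Proposition~\ref{prop:bundle} gives equivalences between $M_j$ and $M'_j$ for $j=1,2,3$. Let $\Phi_j$ be their Mukai vectors, and put $\Phi_B=\Phi_1\otimes\Phi_2$.

\subsection{The Fourier transform of the correspondence}
\begin{lem}\label{lem:nu}
There is $\nu\in\CH^*(Z')$ with $\Phi_B\,\alpha\,\Phi_3^{-1}=\pi'_*\,e_\nu\,i'^*$. The analogous statement holds for $\Phi_B^{-1}\alpha'\Phi_3$.
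\end{lem}

\begin{proof}
In cohomology, $\alpha$ preserves the gradings centred at the middle degree and commutes with the $e_a$, $a\in H^\perp$. It therefore commutes with $\mathfrak{so}(H^\perp\oplus U_0)$, and so with $\tau$. By Proposition~\ref{prop:Z}(b), it commutes with $\gamma(g_U)$ as well, and $\Phi_B\alpha\Phi_3^{-1}$ is homologous to $\pm[Z']$.

By Proposition~\ref{prop:Z}(a), the difference of the twists on $B$ and $M_3$ restricts to $K_Z/2$ on $Z$. So there is a twisted line bundle $\ell$ on $Z$, with $c_1(\ell)=K_Z/2$, which is a kernel between the relevant twisted categories. As $N_{Z/P}=\Omega_Z$, Grothendieck--Riemann--Roch gives $v(\ell)=[Z]$ in $\CH^*(P)$. The local-to-global spectral sequence gives $\dim\Ext^2_P(\ell,\ell)\leq b_2(Z)$.

Let $K$ be the transform of $\ell$ by the three equivalences. It is the direct image of a vector bundle along $Z\times P'\to P'$, so it has Tor-amplitude in $[0,\dim Z]$. By Proposition~\ref{prop:support}, $[K]=\pm[F]$ for a sheaf $F$ with equidimensional support. Lemma~\ref{lem:unique} shows that this support is $Z'$. Hence $v(K)$ is pushed forward from $Z'$. The second statement is proved in the same way.
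\end{proof}

Let $e_j$ be multiplication by $b$ on $M_j$. There is a constant $\mu\in\Q^*$, independent of $j$, such that
\[
f_j=\mu\,\Phi_j^{-1}e'_j\Phi_j,\qquad f'_j=\mu\,\Phi_je_j\Phi_j^{-1}
\]
are homologous to the dual Lefschetz operators of $b$ and $b'$. Put $h_j=[e_j,f_j]$, and $e_B=e_1\otimes1+1\otimes e_2$, and so on. We often drop the subscripts.

Clearly $\alpha$ commutes with $e$. By Lemma~\ref{lem:nu}, it commutes with $f$. Consider the anti-involution which transposes an operator and changes the sign of its odd components. It sends $\Phi_j$ to $\Phi_j^{-1}$, $e$ to $-e$, and $f$ to $-f$. So ${}^t\alpha$ also commutes with $e$ and $f$.

By Theorem~\ref{thm:lie}, $(e_3,h_3,f_3)$ is an $\sll_2$-triple. With $\eta=[f_3,e_D]$, the same theorem gives
\begin{equation}\label{eq:rel}
[h_3,e_D]=2e_D,\qquad[\eta,e_D]\in\Q\,e_3.
\end{equation}
Since $\alpha$ has a right inverse, the $\sll_2$-relations hold on $B$. Each of them has the form $R_1\otimes1+1\otimes R_2=0$, with $R_1$ and $R_2$ homologically trivial. Evaluating one factor on $1$ and pairing it with a point gives $R_1=R_2=0$. So the relations hold on $M_1$ and on $M_2$. As $e_j$ and $f_j$ are nilpotent, $h_j$ is diagonalizable, with integer eigenvalues in $[-2n_j,2n_j]$. Everything in the last two paragraphs also holds with primes.

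\begin{lem}\label{lem:exact}
We have $\Phi_B\,\alpha\,\Phi_3^{-1}=\pm\alpha'$ and $\Phi_3\,{}^t\alpha\,\Phi_B^{-1}=\pm{}^t\alpha'$, with the same sign.
\end{lem}

\begin{proof}
Let $1^\circ$ be the lowest weight component of $1$, on $M'_3$ or on $B'$. It is a unit. It spans the lowest weight space of the Chow ring, because the top power of $e'$ is injective on that space and kills $\CH^{>0}$.

The operator $\pi'_*e_\nu i'^*$ commutes with $h'$. By \eqref{eq:rel}, it therefore sends $D^l1^\circ$ to zero for $l<r-1$, and to a multiple of $1^\circ$ for $l=r-1$. By the projective bundle formula, $\nu\cdot i'^*1^\circ$ is a multiple of $\pi'^*1^\circ$. The same argument applies with $1$ in place of $\nu$. So $\nu$ is a constant, necessarily $\pm1$. The anti-involution gives the second identity.
\end{proof}

\subsection{A multiplicative operator}
We first make the triples homogeneous, using Kostant's conjugacy argument. Consider the triples $(x_1,x_2,x_3)$ of homologically trivial operators which commute with $\alpha$, ${}^t\alpha$, $e$ and $e_D$, and which are sums of eigenvectors of $\mathrm{ad}\,h$ with positive eigenvalues. They form a nilpotent Lie algebra $\mathfrak u$, on which $\mathrm{ad}\,h$ is invertible.

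Let $h^0$ be the degree zero part of $h$. Taking degree zero parts in the relations satisfied by $h$ shows that $h^0-h$ commutes with $\alpha$, ${}^t\alpha$, $e$ and $e_D$. It also lies in the image of $\mathrm{ad}\,e$, so it has positive weights. Thus $h^0-h\in\mathfrak u$, and successive approximation gives $q\in\exp\mathfrak u$ with $qhq^{-1}=h^0$. The third member of an $\sll_2$-triple is unique, so $qfq^{-1}$ has pure degree $-1$. Choose $q'$ in the same way, and set
\[
\Gamma_j=q'_j\circ\Phi_j\circ\exp(e_j)\exp(-f_j)\exp(e_j)\circ q_j^{-1},\qquad\Gamma_B=\Gamma_1\otimes\Gamma_2.
\]
\emph{From now on, $h,f,\eta$ denote the conjugates by $q$, and $h',f',\eta'$ the conjugates by $q'$.} They satisfy all the earlier commutation relations. Conjugation by $\Gamma$ acts by
\begin{equation}\label{eq:conj}
h\mapsto h',\quad e\mapsto-\mu e',\quad f\mapsto-\mu^{-1}f',\quad e_D\mapsto\mu e_D,\quad\alpha\mapsto\pm\alpha',\quad{}^t\alpha\mapsto\pm{}^t\alpha'.
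\end{equation}
For $e_D$, note that in cohomology $e_a\mapsto\mu e_{ta}$ for every $a\perp b$, and apply Theorem~\ref{thm:lie} before conjugating by $q$ and $q'$.

The eigenspaces of $h_j+2n_j$ give a Chow--K\"unneth decomposition $\h(M_j)=\bigoplus_k\h^k(M_j)$. We now call $k$ the \emph{weight}. Let $j=1,2$ and $k\leq2$. Then $e^{2n_j-k}$ is split injective on $\h^k$, and it factors through the motive of a smooth complete intersection of dimension $k$. Hence $\h^0$ is the unit motive. Also $\h^1=0$, being a summand without cohomology of the motive of a curve. Finally, $\h^2$ is a summand of the motive of a simply connected surface.

Each $\Gamma_j(1)$ is a non-zero constant, and we rescale so that $\Gamma_j(1)=1$. This changes the last two formulas of \eqref{eq:conj} by mutually inverse scalars.

\begin{lem}\label{lem:mult}
For $j=1,2$, the operator $\Gamma_j$ is compatible with the small diagonals, and the decomposition of $\h(M_j)$ is multiplicative. The class $\ch_l(W)$ has weight $2l$, and $\Gamma_B$ sends it to $\mu^l\ch_l(W')$.
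\end{lem}

\begin{proof}
By \eqref{eq:key} and \eqref{eq:conj}, $\Gamma_B$ conjugates multiplication by $\ch_l(W)$ to multiplication by $\mu^l\ch_l(W')$. Consider the classes $x\in\CH^*(T\times M_1)$ such that
\[
\Gamma_1(x\cdot y)=\Gamma_1(x)\cdot\Gamma_1(y)\quad\text{in }\CH^*(T\times T'\times M'_1)
\]
for all $T'$ and all $y\in\CH^*(T'\times M_1)$. They are stable under sums, products, and operators on $T$. Applying $\Gamma_2^{-1}$ to the identity $\Gamma_B(\ch_l(W)\cdot y)=\Gamma_B(\ch_l(W))\cdot\Gamma_1(y)$ shows that $\ch_l(W)$ is among them. By Proposition~\ref{prop:Z}(d), so is the diagonal. This is the multiplicativity of $\Gamma_1$, and $\Gamma_2$ is treated in the same way. The same argument applies to the automorphisms $2^{h_j+2n_j}$, which gives the assertions on weights.
\end{proof}

\subsection{A weight argument}
The operator $\Gamma_1$ might still have components of negative degree. We now exclude this. A \emph{class on $M$} will mean a class on $T\times M$, for an arbitrary smooth projective $T$.

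Put $s_l=\pi_*\zeta^{r-1+l}$. This Segre class has weight $2l$. For a class $x$ on $M_3$, write $i^*x=\sum_{l<r}x_l\zeta^l$, with $x_l$ on $B$. Then
\[
\alpha(D^ax)=\sum_lx_l\,s_{a+l-r+1}.
\]
This system is triangular. So if $x$ has weight $k$, then $x_l$ has weight $k-2l$. Moreover, $(\Gamma_3x)_l=\mu^l\Gamma_B(x_l)$.

\begin{lem}\label{lem:prim}
Let $x$ be a class of weight $k\geq3$ on $M_3$. Suppose that $i^*(fx)=0$, $i^*x=y_1+y_2$ and $i^*(\eta x)=z_1+z_2$, where $y_j$ and $z_j$ are classes of weight $k$ on $M_j$. Then $i^*x=0$.
\end{lem}

\begin{proof}
By \eqref{eq:rel}, there are constants $c_a$ with
\[
f(D^ax)=D^afx+aD^{a-1}\eta x+c_aD^{a-2}bx.
\]
Apply $\alpha$. For $a=r-1$, we get $f_1y_1=f_2y_2=0$. For $a=r+1$, and with $c=c_{r+1}$, we get
\[
f_B\big(s_2(y_1+y_2)\big)=(r+1)s_1(z_1+z_2)+c\,(b_1+b_2)(y_1+y_2).
\]
The same computation for $x=1$ gives $f_Bs_2=c\,(b_1+b_2)$, since $\eta(1)=0$.

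Write $s_2=s^{40}+s^{22}+s^{04}$ according to the weights on $M_1$ and $M_2$. By Proposition~\ref{prop:Z}(b), $f_2s_1=0$, and $f_2s^{22}=\kappa b_1$ with $\kappa\neq0$. These identities are in codimension at most one, so they can be checked in cohomology. Take the components of weight $(k,2)$ and $(0,2)$ in the two equations above, and apply $f_2$:
\[
\kappa f_1(b_1y_1)+(f_2^2s^{04})\,y_1=2n_2c\,y_1,\qquad 2n_1\kappa+f_2^2s^{04}=2n_2c.
\]
Since $f_1y_1=0$, we have $f_1(b_1y_1)=(2n_1-k)y_1$. Therefore $k\kappa y_1=0$. By symmetry, $y_2=0$.
\end{proof}

\begin{prop}\label{prop:filtered}
For $j=1,2$, the operators $\Gamma_j^{\pm1}$ are filtered, and $\h^k(M_j)=0$ for odd $k$.
\end{prop}

\begin{proof}
For a class $\sum_{l<r}x_l\zeta^l$ on $Z$, let $\mathrm{ev}$ be the component of $x_0$ of weight zero on $M_2$. This is a class on $M_1$. The map $\mathrm{ev}$ is multiplicative modulo the ideal generated by $\mathrm{ev}(c_r(W))$. Apply it to Proposition~\ref{prop:Z}(e). We find that the diagonal, and hence every class $y$ on $M_1$, can be written as
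\begin{equation}\label{eq:gen}
y=\mathrm{ev}(i^*x)+\sum_aa\cdot y_a.
\end{equation}
Here $x$ is a class on $M_3$, and $a$ runs over $\mathrm{ev}(c_r(W))$ and a basis of $\CH^1(M_1)$. If $y$ has pure weight and codimension, all terms can be taken of that weight and codimension. The same holds for $M_2$.

We prove by induction on $k$ that $\Gamma_1$ and $\Gamma_2$ are filtered on $\h^k$. This is clear for $k\leq1$. On $\h^2$, a component of negative degree gives a homologically trivial class of codimension at most one on the product of $M'_j$ with a simply connected surface. So it vanishes. In particular, using also Lemma~\ref{lem:mult}, $\Gamma_1$ does not lower the codimension of the classes $a$ in \eqref{eq:gen}.

Let $k\geq3$, and let $x$ be a class on $M_3$ of weight $k$ and codimension $m$. Let $x'$ be a homogeneous component of $\Gamma_3x$ of codimension less than $m$. By induction, $\Gamma_B$ is filtered on $\h^a\otimes\h^{a'}$ whenever $a,a'<k$. So only the weights $(k,0)$ and $(0,k)$ contribute to $i'^*x'$ and to $i'^*(\eta'x')$, and nothing contributes to $i'^*(f'x')$. Lemma~\ref{lem:prim} gives $i'^*x'=0$. Hence $\Gamma_1$ does not lower the codimension of $\mathrm{ev}(i^*x)$. The other terms in \eqref{eq:gen} are handled by multiplicativity and induction. This completes the induction. The inverses are treated symmetrically.

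Finally, suppose $k$ is the least odd integer for which $\h^k(M_1)\oplus\h^k(M_2)\neq0$. Then $k\geq3$, and every class of weight $k$ on $M_3$ satisfies the hypotheses of Lemma~\ref{lem:prim}. This contradicts \eqref{eq:gen}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:step}}
By Lemma~\ref{lem:mult} and Proposition~\ref{prop:filtered}, the degree zero part of $\Gamma_1$ is an isomorphism of algebra objects. Compose it with the algebra automorphism that is $(\pm\mu)^{-k}$ on $\h^{2k}$. The result acts as $\pm t$ on $b^\perp\subset\HH^2$, and sends $b$ to $\mp b'$. By the Fujiki relation, it preserves the degree of zero-cycles. It therefore respects the Frobenius structures \cite[Proposition~2.11]{FV}.\qed

\section{Isogenous varieties of $\Kn$-type}\label{sec:proof}

It remains to factor an arbitrary isogeny into steps covered by Theorem~\ref{thm:step}, and to specialize. Fix a primitive $v\in\Lambda$ with $v^2=2n-2$, and a subspace $N\ni v$ of signature $(2,1)$.

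\subsection{Factoring an isometry}
\begin{lem}\label{lem:adm}
Let $\bar N_0$ be a subgroup of $\bar N=(N\cap\Lambda)/\Z v$ with finite cyclic quotient. Then infinitely many elements of $\bar N_0$ have a lift $w$ such that $(v,w)$ is admissible for $N$.
\end{lem}

\begin{proof}
Projection to $v^\perp$ gives $\bar N$ a form of signature $(1,1)$. Fix a closed sector on which the form is negative. It contains $\gg R^2$ vectors $\bar w\in\bar N_0$ of height between $R$ and $2R$ that are primitive in $\bar N$. For each of them, take the lift $w$ with $w^2>0$ for which $r=(v,w)$ is positive and minimal. For large $R$, we have $(w-v)^2\leq0$, and both $r$ and $(v+w)^2$ are $O(R)$.

The pair fails to be admissible only if $(w-v)^2\in\{0,-2\}$, or if $(v+w)^2$ lies in the square class of $-\det N$. For each $r$, this leaves $O(R^{1/2})$ values of $\bar w^2$. A fixed non-degenerate binary form takes a given non-zero value at $O(R^\epsilon)$ points of height $O(R)$. So there are only $O(R^{3/2+\epsilon})$ failures.
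\end{proof}

\begin{lem}\label{lem:factor}
Let $\varphi\in\mathrm O^+(\Lambda_\Q)$ fix $v$. Then $\varphi=\psi_m\cdots\psi_1$, where each $\psi_l$ is of one of two kinds. Either it lies in $\mathrm O^+(\Lambda)$ and fixes $v$, or it is some $t_k$, for a hyperbolic plane orthogonal to a pair $(v,w)$ that is admissible for $\psi_{l-1}\cdots\psi_1N$.
\end{lem}

\begin{proof}
Suppose first that $\varphi$ fixes an admissible pair, spanning $H$. Choose a hyperbolic plane $U\subset H^\perp$. Conjugating integral Eichler transvections by products of the $t_k$ and of $t_k^{-1}=g_Ut_kg_U$ gives all rational transvections based at the two isotropic lines of $U$. These generate the spinor kernel of $\mathrm{SO}(H^\perp_\Q)$; see \cite{GHS}. The isometry $t_k$ has spinor norm $k$, and $\det g_U=-1$. So the $t_k$ and the integral isometries fixing $H$ generate $\mathrm O^+(H^\perp_\Q)$. All of them preserve the admissibility of the pair.

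In general, Lemma~\ref{lem:adm} gives a pair $(v,w)$ admissible for $N$. It then gives a pair $(v,w')$ admissible for $\varphi N$, such that $(\varphi w,w')\in\Z$ and $v,w,\varphi^{-1}w'$ are independent. These three vectors span an even lattice of rank three, which embeds primitively in $\Lambda$. By uniqueness of primitive embeddings in rank two, we may assume that this embedding fixes $v$ and $w$. Let $w''$ be the image of $\varphi^{-1}w'$.

By Witt's theorem, some $\varphi_1\in\mathrm O^+(\Lambda_\Q)$ fixes $v$ and $w$ and sends $\varphi^{-1}w'$ to $w''$. By uniqueness again, some $g\in\mathrm O^+(\Lambda)$ fixes $v$ and sends $w''$ to $w'$. Then $\varphi_2=\varphi\varphi_1^{-1}g^{-1}$ fixes $v$ and $w'$. The first case applies to both rational factors of $\varphi=\varphi_2g\varphi_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Mark $X$ and $Y$ so that they lie in $\MM_v$. One of $\pm\varphi$, extended by $v\mapsto v$, lies in $\mathrm O^+(\Lambda_\Q)$. Choose a plane in $\NS(X)_\Q$ that contains an ample class of $X$ and the preimage of an ample class of $Y$. Let $N$ be the span of this plane and $v$. The Kuranishi families of $X$ and $Y$ restrict to projective families $X_p$ and $Y_p$ over a connected neighbourhood $V\subset\Omega_N$ of the period of $X$. Their fibres have periods $p$ and $\varphi p$.

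Factor $\pm\varphi$ as in Lemma~\ref{lem:factor}. For $p$ in a comeagre subset of $V$, Theorem~\ref{thm:step} applies to every factor of the second kind. Factors of the first kind only change the marking, and changes of birational model are covered by \S\ref{ss:mark}. The two signs in Theorem~\ref{thm:step} also give an automorphism acting as $-1$ on $N^\perp$. So, for all such $p$, there is an isomorphism of Frobenius algebra objects $\h(X_p)\to\h(Y_p)$ acting as $\varphi$ on $N^\perp$.

The cycles on the fibres $X_p\times Y_p$ are parametrized by countably many analytic spaces proper over $V$. Being an isomorphism of Frobenius algebra objects amounts to finitely many identities in Chow groups. These hold on a countable union of closed analytic subsets of each parameter space, and the action on $N^\perp$ is locally constant. By Baire's theorem, one such subset maps onto $V$. A point of it above the period of $X$ gives the required isomorphism.\qed

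\subsection{Proof of Corollary~\ref{cor:torelli}}
Theorem~\ref{thm:main} is $(i)\Rightarrow(iii)$, and $(iii)\Rightarrow(iv)\Rightarrow(v)$ are clear. By the Fujiki relation, an isomorphism as in $(v)$ is a similitude on $\HH^2$. Its multiplier is a square, since $b_2=23$ is odd. This gives $(i)$.

The equivalence of $(i)$ and $(ii)$ follows from known results. By \cite{M4}, an isogeny is, up to sign, a product of changes of marking and of isometries $t_k$. Each $t_k$ gives a twisted equivalence between suitable birational models (Proposition~\ref{prop:bundle}), and birational models are derived equivalent \cite{MSYZ}. Conversely, Taelman's argument \cite{Tae} uses only the action of Hochschild cohomology on Hochschild homology, so it applies to twisted equivalences, as in \S\ref{sec:support}. It shows that an equivalence conjugates the LLV algebras, and so induces a Hodge similitude of the spaces $\HH^2\oplus U_0$. These have odd dimension, so the similitude can be rescaled to an isometry. Witt cancellation on the algebraic parts then gives $(i)$; compare \cite{MSY}.\qed

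\subsection{Proof of Corollary~\ref{cor:moduli}}
The rational Mukai lattices of the two surfaces are Hodge isometric. By Witt's theorem for their algebraic parts, the isometry can be chosen to match the two Mukai vectors. So $X$ and $Y$ are isogenous. Their Picard rank exceeds that of the surfaces by one, so Theorem~\ref{thm:main} applies.\qed

\section{Picard rank one}

The conjecture of Fu and Vial suggests that Theorem~\ref{thm:main} should hold with no condition on the Picard rank. We have not proved this, and the condition is used twice. If $X$ has Picard rank one, then the algebraic part of its Mukai lattice is a positive definite plane. It contains no indefinite sublattice $H$, so the contraction used in Lemma~\ref{lem:unique} is missing. Moreover, the Lie algebra of Theorem~\ref{thm:lie} becomes $\sll_2(\Q)$, and there is no unit of infinite order to produce the relations \eqref{eq:unit}. The varieties covered by Theorem~\ref{thm:main} are dense in every locally complete polarized family. They form only a countable union of divisors, however, so the specialization argument of \S\ref{sec:proof} does not reach the remaining ones.

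\end{document}
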